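\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Krat}{\mathcal{K}_{\mathrm{rat}}}
\newcommand{\UT}{\mathrm{UT}}
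\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On characteristic factors and joint ergodicity for nilpotent group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynomial multiple ergodic averages for actions of nilpotent groups of arbitrary step. First, we prove that the limit of such an average is measurable with respect to the maximal pronilfactor of any transformation that has a nonzero power in each of the groups generated by the increments of the iterates. No ergodicity is assumed. We then show that, for transformations generating a nilpotent group, the pronilfactors are characteristic along pairwise independent polynomials and the rational Kronecker factors are characteristic along independent polynomials. In particular, totally ergodic transformations that generate a nilpotent group are jointly ergodic along independent polynomials. As applications, we obtain optimal lower bounds for nilpotent multiple recurrence and a criterion for the density of polynomial orbits.
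\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A measure preserving system is a Lebesgue probability space $(X,\cX,\mu)$ with a measure preserving action of a countable group $G$. A factor is \emph{characteristic} for a multiple ergodic average if the functions can be replaced by their conditional expectations on it without changing the limit. For $\Z$-actions, Host and Kra \cite{HK1,HK2} and Leibman \cite{L2} showed that inverse limits of nilsystems are characteristic for polynomial averages. The same structure governs minimal topological systems \cite{HKM,GHSWY}. In \cite{Al1}, \'Alvarez carried the ergodic and the topological statements for arithmetic progressions to finitely generated abelian groups, and pointed to nilpotent groups as a further case for the associated recurrence results.

Nilpotent groups are the natural setting for these questions. Multiple recurrence holds for them by a theorem of Leibman \cite{L1}, and polynomial averages converge by a theorem of Walsh \cite{W}. Both statements fail for solvable groups of exponential growth \cite{BL2}. However, Walsh's proof does not identify the limit. In this paper, we find characteristic factors for nilpotent actions of every step, and we use them to compute the limit along independent polynomials.

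\subsection{Characteristic factors}
By an \emph{integer polynomial} we mean a polynomial with rational coefficients that maps $\Z^r$ to $\Z$. A map $g\colon\Z^r\to G$ is \emph{polynomial} if $g(n)=a_1^{p_1(n)}\cdots a_k^{p_k(n)}$ for some $a_i\in G$ and integer polynomials $p_i$. Its \emph{group of increments} is
\[
H(g)=\langle g(n)^{-1}g(n'):n,n'\in\Z^r\rangle .
\]
We write $\Av_n$ for the limit of the averages along F\o lner sequences of $\Z^r$, and $\cZ_\infty(T)$ for the join of the Host--Kra factors of a transformation $T$. Our first result is the following (Theorem \ref{thm:main}).

\begin{theorem*}
Let $(X,\cX,\mu,G)$ be a measure preserving system with $G$ nilpotent, and let $g_1,\dots,g_\ell\colon\Z^r\to G$ be polynomial maps. Suppose that each $H(g_j)$ contains a nonzero power of $T\in G$. Then, for all $f_1,\dots,f_\ell\in L^\infty(\mu)$, the $L^2$-limit
\[
\Av_n\ f_1(g_1(n)x)\cdots f_\ell(g_\ell(n)x)
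\]
is measurable with respect to $\cZ_\infty(T)$.
\end{theorem*}

The main difficulty is that $\cZ_\infty(T)$ need not be $G$-invariant, so it is not a factor of the system. For commuting transformations, results of this kind are proved with box seminorms and concatenation, and both tools rely on commutativity. We use neither. Instead, we let the exponents range over a ring $R$ of polynomials in infinitely many variables, and we show that the limit is built by relatively compact extensions for groups of the form $\{T^a:a\in qR\}$. Since a new variable is always available, such extensions cannot detect a function orthogonal to $\cZ_\infty(T)$.

Several ingredients have earlier sources. Primitive extensions come from Furstenberg and Katznelson \cite{FuK} and, for finitely generated nilpotent groups, from Leibman \cite{L1}. We need them for larger groups and give full proofs. The use of semidirect products to linearize polynomial maps appears in \cite{L3}, and the use of all extensions of a system at once is modeled on Austin's work \cite{Au}. The idea that a uniform version of distality characterizes nilpotent structure goes back to Tao \cite{Ta} and Szegedy \cite{Sz}.

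\subsection{Joint ergodicity}
Integer polynomials are \emph{independent} if no nontrivial linear combination of them is constant. They are \emph{pairwise independent} if they are nonconstant and any two of them are independent. Let $\Krat(T)$ be the $\sigma$-algebra generated by the sets that are invariant under some nonzero power of $T$. We prove the following (Theorems \ref{thm:pairwise} and \ref{thm:rational}).

\begin{theorem*}
Let $T_1,\dots,T_\ell$ be invertible measure preserving transformations of $(X,\cX,\mu)$ that generate a nilpotent group, and let $p_1,\dots,p_\ell$ be integer polynomials. For $f_i\in L^\infty(\mu)$, consider
\begin{equation}\label{eq:average}
\Av_n\ f_1(T_1^{p_1(n)}x)\cdots f_\ell(T_\ell^{p_\ell(n)}x).
\end{equation}
\begin{enumerate}[label=(\arabic*)]
\item If the polynomials are pairwise independent, then \eqref{eq:average} does not change when each $f_i$ is replaced by $\E(f_i\mid\cZ_\infty(T_i))$.
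\item If the polynomials are independent, then \eqref{eq:average} does not change when each $f_i$ is replaced by $\E(f_i\mid\Krat(T_i))$.
\end{enumerate}
In particular, \eqref{eq:average} equals $\prod_i\int f_i\,d\mu$ if the $T_i$ are weakly mixing in case (1), or totally ergodic in case (2).
\end{theorem*}

For one totally ergodic transformation, (2) is due to Frantzikinakis and Kra \cite{FKr}. For commuting transformations, (1) was proved for polynomials of distinct degrees by Chu, Frantzikinakis and Host \cite{CFH}, and both parts were proved by Frantzikinakis and Kuca \cite{FKu}. We refer to \cite{Ku} for a survey.

Much less was known for nilpotent groups. Bergelson and Leibman \cite{BL1} treated two linear iterates. The closest work to ours is that of Koutsogiannis, Kuca and Sun \cite{KKS}, which concerns groups of step two and polynomials of distinct degrees. The theorem above has neither restriction. For groups of arbitrary step, Candela and Szegedy \cite{CS} described the Host--Kra factors of the whole action, and Andreevski and Hern\'andez \cite{AH} decomposed polynomial correlation sequences into a generalized nilsequence and a null-sequence. Those two theorems do not say which part of each $f_i$ contributes to \eqref{eq:average}.

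Part (2) does not follow from (1) by equidistribution alone, because the nilsystems attached to different $T_i$ are coupled in an unknown way. We exclude resonances between them by combining Leibman's recurrence theorem with a theorem of P.~Hall on simple modules.

\subsection{Applications}
If the $p_i$ are independent and vanish at $0$, we obtain that
\[
\mu\big(A\cap T_1^{-p_1(n)}A\cap\dots\cap T_\ell^{-p_\ell(n)}A\big)>\mu(A)^{\ell+1}-\varepsilon
\]
for a syndetic set of $n$, with no ergodicity assumption (Corollary \ref{cor:khintchine}). We also obtain dense polynomial orbits for nilpotent groups of homeomorphisms, under hypotheses on the generators only (Corollary \ref{cor:dense}). For related topological results, see \cite{HSY,Al2}.

Two questions are left open. We do not show that $\cZ_\infty(T)$ can be replaced by a factor of finite step in the first theorem or in (1), as is known for (1) in the commuting case \cite{FKu}. Also, our topological application has a measure-theoretic hypothesis, so it is not a saturation theorem for all minimal nilpotent actions.

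\section{Background}

\subsection{Measure preserving systems}
Functions are real valued unless we say otherwise. If a group $\Gamma$ acts on $X$, we write $\gamma f=f\circ\gamma^{-1}$. All $\sigma$-algebras are taken modulo null sets. Two $\sigma$-algebras $\cW,\cZ\supseteq\cY$ are \emph{independent over} $\cY$ if $\E(w\mid\cZ)=\E(w\mid\cY)$ for all $w\in L^\infty(\cW)$. The join of an empty family of $\sigma$-algebras over $\cY$ is $\cY$.

In Sections \ref{sec:compact}, \ref{sec:primitive} and \ref{sec:dual} we allow arbitrary probability spaces; no disintegration of measures is used there. An \emph{extension} of $X$ is a system $X'$ with an equivariant embedding of unital algebras $L^\infty(X)\to L^\infty(X')$ that preserves integrals. We then regard $\cX$ as a subalgebra of $\cX'$.

By the theorems of Gelfand and Riesz, a commutative unital $C^*$-algebra with a state, and a group of automorphisms preserving it, define a system. We use this in two ways.
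\begin{enumerate}[label=(\roman*)]
\item If $X'$ and $X''$ extend $(X,\cY)$, their \emph{relative product} $X'\times_\cY X''$ is defined by the state $f'\otimes f''\mapsto\int\E(f'\mid\cY)\E(f''\mid\cY)\,d\mu$.
\item If $\M$ is a mean on a set $\Omega$, we denote by $X\times\Omega$ the space defined by the algebra of bounded families $(F_\omega)_{\omega\in\Omega}$ in $L^\infty(X)$ and the state $\M_\omega\int F_\omega\,d\mu$. We write $F(x,\omega)=F_\omega(x)$ and identify $L^\infty(X)$ with the constant families.
\end{enumerate}

\subsection{Polynomial averages}
If a bounded sequence on $\Z^r$ has the same average along every F\o lner sequence, then every invariant mean gives it that value. We use the following two theorems.

\begin{theorem}[{\cite{W}, see also \cite{ZK}}]\label{thm:walsh}
Let $G$ be a nilpotent group acting on $(X,\cX,\mu)$, let $g_j\colon\Z^r\to G$ be polynomial maps and let $f_j\in L^\infty(\mu)$. The averages of $\prod_{j=1}^\ell f_j\circ g_j(n)$ converge in $L^2(\mu)$ along every F\o lner sequence, and the limit does not depend on the sequence.
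\end{theorem}

\begin{theorem}[\cite{L1}]\label{thm:recurrence}
Let $G$ be a nilpotent group acting on $(X,\cX,\mu)$ and let $g_1,\dots,g_\ell\colon\Z\to G$ be products of sequences $a^{p(n)}$ with $a\in G$ and $p$ an integer polynomial vanishing at $0$. If $\mu(E)>0$, then $\mu(\bigcap_jg_j(n)E)>0$ for some $n\geq1$.
\end{theorem}

We also recall three facts about a finitely generated nilpotent group $G$ (see \cite{Se}). Its subgroups are finitely generated. A subgroup whose image in $G/[G,G]$ has finite index has finite index in $G$. If $G$ is torsion free, then it embeds in a group $\UT_d(\Z)$ of upper unitriangular matrices.

\subsection{Nilsystems and Host--Kra seminorms}
Let $T$ be an invertible measure preserving transformation, not necessarily ergodic, and let $\mathcal I(T)$ be its $\sigma$-algebra of invariant sets. Put
\[
\nnorm{f}_1=\|\E(f\mid\mathcal I(T))\|_2,\qquad
\nnorm{f}_{s+1}^{2^{s+1}}=\Av_n\nnorm{f\cdot f\circ T^n}_s^{2^s}.
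\]
There are increasing $T$-invariant $\sigma$-algebras $\cZ_s(T)$ such that $\E(f\mid\cZ_s(T))=0$ if and only if $\nnorm{f}_{s+1}=0$ (see \cite{HK1} and \cite[Section 2]{CFH}). We set $\cZ_\infty(T)=\bigvee_s\cZ_s(T)$. The condition $\E(f\mid\cZ_\infty(T))=0$ is preserved when $f$ is lifted to an extension. One has $\Krat(T)\subseteq\cZ_1(T)$, and $\cZ_\infty(T)$ is trivial if $T$ is weakly mixing.

\begin{theorem}[\cite{L2}]\label{thm:single}
Let $a_1,\dots,a_k$ be nonconstant integer polynomials on $\Z^r$ with nonconstant pairwise differences, and let $f_1,\dots,f_k\in L^\infty(\mu)$. If $\E(f_1\mid\cZ_\infty(T))=0$, then $\Av_n\prod_if_i\circ T^{a_i(n)}=0$ in $L^2(\mu)$.
\end{theorem}

This is stated in \cite{L2} for ergodic $T$. The general case follows because $\nnorm{f}_s^{2^s}$ is the integral of the same quantity over the ergodic components.

An \emph{$s$-step nilsystem} is a translation by an element $a\in N$ on $N/\Lambda$, where $N$ is an $s$-step nilpotent Lie group and $\Lambda$ is a discrete cocompact subgroup. An \emph{$s$-step nilsequence} is a uniform limit of sequences $F(a^mz)$, $m\in\Z$, with $F$ continuous and $z\in N/\Lambda$. We need the following facts.

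\begin{theorem}\label{thm:nil}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item \cite[Proposition 3.1]{CFH} Every $f\in L^\infty(\cZ_s(T))$ is an $L^1$-limit of uniformly bounded functions $f'$ such that $(f'(T^mx))_m$ is an $s$-step nilsequence for almost every $x$.
\item \cite{HKM} The orbit closure of an $s$-step nilsequence under the shift is an inverse limit of minimal nilsystems.
\item \cite{L3} Let $Y=N/\Lambda$ be connected, let $y\in Y$ and let $g\colon\Z^r\to N$ be polynomial. Then $g(n)y$ is equidistributed in $Y$ along every F\o lner sequence if and only if the same holds for its image in the torus $[N^\circ,N^\circ]\backslash Y$.
\end{enumerate}
\end{theorem}

The group $N$ acts on the torus in (3) by unipotent affine maps. Minimal nilsystems are uniquely ergodic.

\subsection{Relative compactness}\label{sec:compact}
The material of this subsection is classical (see \cite{Fu}). We include proofs because our actions are not ergodic and our spaces need not be standard. Let $\Gamma$ be a countable nilpotent group acting on $X$, and let $\cY$ be a $\Gamma$-invariant $\sigma$-algebra.

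A function $f\in L^\infty(X)$ is \emph{compact along $S\subseteq\Gamma$ over $\cY$} if for every $\varepsilon>0$ there are $\phi_1,\dots,\phi_k\in L^\infty(X)$ such that every $\gamma f$, $\gamma\in S$, is within $\varepsilon$ in $L^2$ of a function
\begin{equation}\label{eq:compact}
\sum_{i=1}^kc_i\phi_i,\qquad c_i\in L^\infty(\cY),\quad |c_i|\leq1 .
\end{equation}
These functions form an algebra that contains $L^\infty(\cY)$ and is closed under bounded $L^2$-limits. Hence it equals $L^\infty(\cC_S(\cY))$ for a $\sigma$-algebra $\cC_S(\cY)$. This $\sigma$-algebra increases with $\cY$ and decreases with $S$, and $\gamma\cC_S(\cY)=\cC_{\gamma S\gamma^{-1}}(\cY)$. If $H$ is a subgroup, then $\cC_H(\cY)$ is defined as soon as $\cY$ is $H$-invariant. It is $H$-invariant and contains the $H$-invariant sets.

\begin{lemma}\label{lem:dichotomy}
Let $H$ be a subgroup of $\Gamma$ and let $f\in L^\infty(X)$.
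\begin{enumerate}[label=(\arabic*)]
\item $\E(f\mid\cC_H(\cY))=0$ if and only if $\Av_{\gamma\in H}\|\E(f\cdot\gamma f\mid\cY)\|_2^2=0$.
\item These conditions hold if there are $\gamma_1,\gamma_2,\ldots\in H$ with $\E(\gamma_if\cdot\gamma_jf\mid\cY)=0$ for $i\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ be the projection of $f\otimes f$ on the $H$-invariant vectors of $L^2(X\times_\cY X)$. By the mean ergodic theorem,
\[
\Av_{\gamma\in H}\|\E(\phi\cdot\gamma f\mid\cY)\|_2^2=\langle\phi\otimes\phi,\Psi\rangle\qquad(\phi\in L^\infty(X)).
\]
For $\phi=f$ this is $\|\Psi\|_2^2$. Suppose that $\Psi=0$. If $u\in L^\infty(\cC_H(\cY))$ and the $\phi_i$ are as in \eqref{eq:compact} for $u$, then
\[
|\langle f,u\rangle|=|\langle\gamma f,\gamma u\rangle|\leq\varepsilon\|f\|_2+\sum_i\|\E(\phi_i\cdot\gamma f\mid\cY)\|_2 .
\]
Averaging over $\gamma$ and letting $\varepsilon\to0$ gives $\langle f,u\rangle=0$.

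Conversely, let $u$ be the conditional expectation of $\Psi\cdot(1\otimes f)$ on the first coordinate. Then $\gamma u$ is the conditional expectation of $\Psi\cdot(1\otimes\gamma f)$. If $\Psi$ is close in $L^2$ to $\sum_i\phi_i\otimes\psi_i$, then $\gamma u$ is close to $\sum_i\E(\psi_i\cdot\gamma f\mid\cY)\phi_i$, uniformly in $\gamma\in H$. So $u\in L^\infty(\cC_H(\cY))$. Since $\langle f,u\rangle=\|\Psi\|_2^2$, we get (1).

In (2), the vectors $\gamma_i(f\otimes f)$ are pairwise orthogonal, have the same norm and have the same projection $\Psi$. Hence $\Psi=0$.
\end{proof}

An $H$-invariant $\sigma$-algebra $\cW\supseteq\cY$ is \emph{weakly mixing for $H$ over $\cY$} if $\cW\cap\cC_H(\cY)=\cY$.

\begin{lemma}\label{lem:basic}
Let $H$ be a subgroup of $\Gamma$ and let $\cW\supseteq\cY$ be $H$-invariant.
\begin{enumerate}[label=(\arabic*)]
\item The conditional expectations on $\cW$ and on $\cC_H(\cY)$ commute. In particular, $\cW$ is weakly mixing for $H$ over $\cY$ if and only if it is independent of $\cC_H(\cY)$ over $\cY$. For $f\in L^\infty(\cW\cap\cC_H(\cY))$, the $\phi_i$ in \eqref{eq:compact} can be taken in $L^\infty(\cW)$.
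\item Suppose that $\cW$ is weakly mixing for $H$ over $\cY$, and that $\cZ\supseteq\cY$ is $H$-invariant and independent of $\cW$ over $\cY$. Then $\cW\vee\cZ$ is weakly mixing for $H$ over $\cZ$.
\item If $\cW\subseteq\cC_S(\cY)$, then $\cW\cap\cC_H(\cY)\subseteq\cC_{SH}(\cY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\E(\cdot\mid\cW)$ to \eqref{eq:compact} shows that this projection preserves $L^\infty(\cC_H(\cY))$, and gives (1).

For (2), the orthogonal complement of $L^2(\cZ)$ in $L^2(\cW\vee\cZ)$ is spanned by the functions $f=wz$ with $w\in L^\infty(\cW)$, $\E(w\mid\cY)=0$ and $z\in L^\infty(\cZ)$. For these, $\E(f\cdot\gamma f\mid\cZ)=z\cdot\gamma z\cdot\E(w\cdot\gamma w\mid\cY)$, and Lemma \ref{lem:dichotomy} applies.

For (3), let $f\in L^\infty(\cW\cap\cC_H(\cY))$ and take the $\phi_i$ in $L^\infty(\cW)$. For $s\in S$ and $\gamma\in H$, the function $s\gamma f$ is within $\varepsilon$ of $\sum_i(sc_i)(s\phi_i)$. Since each $\phi_i$ is compact along $S$, the result follows.
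\end{proof}

\subsection{Unipotent groups}\label{sec:unipotent}
Let $R$ be the ring of integer polynomials in the variables $h_1,h_2,\dots$, each element involving finitely many of them. Let $\K$ be its field of fractions, which is countable. The sets $qR$, with $q\in R\setminus\{0\}$, form a base of neighborhoods of $0$ for a ring topology on $\K$. Thus every finite-dimensional vector space over $\K$ has a natural topology, and polynomial maps are continuous.

A unipotent algebraic group over $\K$ has the form $U=\exp\fg$, where $\fg$ is a finite-dimensional nilpotent Lie algebra over $\K$. The maps $\exp$ and $\log$ are polynomial, and the algebraic subgroups of $U$ are the sets $\exp\fh$ with $\fh$ a subalgebra. We regard $U$ as a countable topological group. A \emph{line} in $U$ is a subgroup $\exp(R\xi)$ with $\xi\in\fg\setminus\{0\}$.

\begin{lemma}\label{lem:lines}
Let $\fh$ be a subalgebra of $\fg$ and let $\xi\in\fg\setminus\fh$.
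\begin{enumerate}[label=(\arabic*)]
\item Every neighborhood of the identity in $\exp(\K\xi)$ contains a line.
\item If $\Ad_{\exp(t\xi)}\fh=\fh$ for some $t\neq0$, then $[\xi,\fh]\subseteq\fh$.
\item If $[\xi,\fh]\subseteq\fh$ and $H$ is an open subgroup of $\exp\fh$, then $H\exp(R\xi)$ is a neighborhood of the identity in $\exp(\fh+\K\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), take $\exp(Rq\xi)$ for a suitable $q$. Part (2) holds because $\operatorname{ad}(t\xi)$ is a polynomial in $\Ad_{\exp(t\xi)}$. For (3), let $\eta\in\fh$ and $t\in\K$. The element $\exp(\eta+t\xi)\exp(-t\xi)$ belongs to $\exp\fh$ and depends polynomially on $(\eta,t)$. For $(\eta,t)$ near $0$ it belongs to $H$, and $t\in R$.
\end{proof}

We write $\bG=\UT_d(R)$. For $q\in R\setminus\{0\}$, let $\bG(q)$ be the group of elements of $\bG$ whose entries above the diagonal lie in $qR$. These groups are normal in $\bG$ and form a base of neighborhoods of the identity in $\UT_d(\K)$.

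\section{Primitive extensions}\label{sec:primitive}

\subsection{A disjointness lemma}
In this subsection we show that an extension that is weakly mixing for several subgroups is independent of all their compact functions at once.

\begin{lemma}\label{lem:disjoint}
Let $\Gamma$ be a countable nilpotent group acting on $X$, and let $\cY\subseteq\cW$ be $\Gamma$-invariant. Let $\mathcal H$ be a family of subgroups such that $\cW$ is weakly mixing over $\cY$ for each of them. Then $\cW$ is independent of $\bigvee_{H\in\mathcal H}\cC_H(\cY)$ over $\cY$.
\end{lemma}

\begin{proof}
Say that $H$ has \emph{depth} at most $k$ in $\Gamma$ if there is a chain $H=N_k\unlhd\dots\unlhd N_0=\Gamma$. The depth of every subgroup is at most the step of $\Gamma$. We argue, for all $\Gamma$ at once, by induction on a bound $k$ for the depths of the members of $\mathcal H$. The case $k=0$ is Lemma \ref{lem:basic}(1).

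Let $k\geq1$. It is enough to treat a finite family $H_1,\dots,H_s$. Define $\Gamma$-invariant $\sigma$-algebras by
\[
\cZ^0=\cY,\qquad \cZ^i=\bigvee_{\gamma\in\Gamma}\cC_{\gamma H_i\gamma^{-1}}(\cZ^{i-1}).
\]
Suppose that $\cW$ is independent of $\cZ^{i-1}$ over $\cY$. Since $\cW$ is $\Gamma$-invariant, it is weakly mixing over $\cY$ for every conjugate of $H_i$. By Lemma \ref{lem:basic}(2), so is $\cW\vee\cZ^{i-1}$ over $\cZ^{i-1}$. All these conjugates have depth at most $k-1$ in one normal subgroup of $\Gamma$. By the induction hypothesis for that subgroup, $\cW\vee\cZ^{i-1}$ is independent of $\cZ^i$ over $\cZ^{i-1}$. Hence $\cW$ is independent of $\cZ^i$ over $\cY$. Finally, $\cZ^s$ contains every $\cC_{H_i}(\cY)$.
\end{proof}

\subsection{Independence of primitive extensions}
Throughout this subsection, $\Gamma$ is an open subgroup of a unipotent group $U=\exp\fg$ over $\K$. It acts on $X$, and $\cY$ is a $\Gamma$-invariant $\sigma$-algebra. For a subalgebra $\fh$ of $\fg$, put $N_\Gamma(\fh)=\{\gamma\in\Gamma:\Ad_\gamma\fh=\fh\}$.

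\begin{definition}
A $\sigma$-algebra $\cW\supseteq\cY$ is \emph{primitive of type $\fh$} over $\cY$ if:
\begin{enumerate}[label=(P\arabic*)]
\item $\cW\subseteq\cC_H(\cY)$ for some open subgroup $H$ of $\Gamma\cap\exp\fh$;
\item $\cW$ is invariant under $N_\Gamma(\fh)$;
\item $\cW$ is weakly mixing over $\cY$ for every line $L\subseteq N_\Gamma(\fh)$ with $L\not\subseteq\exp\fh$.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:dichotomy}, these properties persist when $X$ is replaced by an extension. Let $\cO=\{\Ad_\gamma\fh:\gamma\in\Gamma\}$. For $\fk=\Ad_\gamma\fh$, the $\sigma$-algebra $\cW_\fk=\gamma\cW$ is well defined by (P2), and it is primitive of type $\fk$. All members of $\cO$ have the same dimension. So, by (P1) and Lemma \ref{lem:lines}(1), for distinct $\fk,\fk'\in\cO$ every neighborhood of the identity contains a line $L\subseteq\Gamma\cap\exp\fk'$ such that
\begin{equation}\label{eq:other}
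L\not\subseteq\exp\fk\quad\text{and}\quad\cW_{\fk'}\subseteq\cC_L(\cY).
\end{equation}

The point of the next result is that the lines in it need not preserve $\cW$.

\begin{proposition}\label{prop:independence}
Let $\cW$ be primitive of type $\fh$ over $\cY$.
\begin{enumerate}[label=(\arabic*)]
\item The $\sigma$-algebras $\cW_\fk$, $\fk\in\cO$, are jointly independent over $\cY$.
\item $\cW$ is independent over $\cY$ of the join of the $\cC_L(\cY)$, where $L$ ranges over the lines in $\Gamma$ not contained in $\exp\fh$.
\end{enumerate}
\end{proposition}

Put $\wh\cW=\bigvee_{\fk\in\cO}\cW_\fk$. For a finite nonempty set $S\subseteq\cO$, a \emph{monomial with support $S$} is a product $\prod_{\fk\in S}w_\fk$, where $w_\fk\in L^\infty(\cW_\fk)$ and $\E(w_\fk\mid\cY)=0$. Once (1) is known, the monomials span a dense subspace of $L^2(\wh\cW)\ominus L^2(\cY)$, and $\E(ww'\mid\cY)=0$ for monomials $w,w'$ with different supports.

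\begin{proof}
We use induction on $\dim\fg$. There is nothing to prove if $\fh=\fg$. Otherwise, choose a proper ideal $\fm$ of $\fg$ containing $\fh$, and put $\Gamma'=\Gamma\cap\exp\fm$. Each $\fk\in\cO$ lies in $\fm$, and $\cW_\fk$ is primitive for the action of $\Gamma'$. By statement (2) for $\Gamma'$ and by \eqref{eq:other}, each $\cW_\fk$ is independent over $\cY$ of the join of the others. This proves (1).

Let $L=\exp(R\xi)\subseteq\Gamma$ be a line with $\xi\notin\fm$. We claim that $\wh\cW$ is weakly mixing for $L$ over $\cY$. It suffices to show that $\E(w\mid\cC_L(\cY))=0$ for every monomial $w=\prod_{\fk\in S}w_\fk$.

Suppose first that $\xi$ normalizes every $\fk\in S$. By (1), for $\gamma\in L$ we have
\[
\E(w\cdot\gamma w\mid\cY)=\prod_{\fk\in S}\E(w_\fk\cdot\gamma w_\fk\mid\cY).
\]
As $\xi\notin\fk$, we conclude by (P3) and Lemma \ref{lem:dichotomy}(1).

Suppose now that $\xi$ does not normalize some $\fk\in S$. Then the sets $\Ad_{\exp(j\xi)}S$, $j\in\N$, are distinct. Indeed, otherwise a nonzero power of $\exp\xi$ would fix each member of $S$, contrary to Lemma \ref{lem:lines}(2). So the monomials $\exp(j\xi)w$ have distinct supports, and Lemma \ref{lem:dichotomy}(2) applies. The claim is proved.

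Let $\cZ$ be the join of the $\cC_L(\cY)$ over all lines $L\subseteq\Gamma$ not contained in $\exp\fm$. It is $\Gamma$-invariant because $\fm$ is an ideal. By the claim and Lemma \ref{lem:disjoint}, $\wh\cW$ is independent of $\cZ$ over $\cY$. By Lemma \ref{lem:basic}(2), $\cW\vee\cZ$ is then primitive of type $\fh$ over $\cZ$ for the action of $\Gamma'$. The induction hypothesis shows that it is independent over $\cZ$ of
\[
\cZ'=\bigvee\{\cC_L(\cZ):L\subseteq\Gamma'\text{ a line},\ L\not\subseteq\exp\fh\}.
\]
Therefore $\E(w\mid\cZ')=\E(w\mid\cZ)=\E(w\mid\cY)$ for all $w\in L^\infty(\cW)$. Since $\cZ'$ contains the join in (2), the proof is complete.
\end{proof}

We now show that primitive extensions exist.

\begin{lemma}\label{lem:existence}
Let $\bG$ act on $X$ and let $\cY\neq\cX$ be $\bG$-invariant. There are a subalgebra $\fh$ and $q\in R\setminus\{0\}$ such that, for $H=\bG(q)\cap\exp\fh$, the $\sigma$-algebra $\cW=\cC_H(\cY)$ is different from $\cY$ and primitive of type $\fh$.
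\end{lemma}

\begin{proof}
Among the pairs $(\fh,q)$ with $\cC_H(\cY)\neq\cY$, choose one with $\dim\fh$ maximal. Such pairs exist, as $\fh=0$ gives $\cC_H(\cY)=\cX$. Property (P1) is clear, and (P2) holds because $N_\bG(\fh)$ normalizes $H$. Let $L=\exp(R\xi)$ be as in (P3). By Lemma \ref{lem:lines}, $HL$ contains $\bG(q')\cap\exp(\fh+\K\xi)$ for some $q'\neq0$. By Lemma \ref{lem:basic}(3) and maximality, $\cW\cap\cC_L(\cY)\subseteq\cC_{HL}(\cY)=\cY$.
\end{proof}

\subsection{Primitive extensions and polynomial maps}
A map $g\colon R^r\to\bG$ is \emph{polynomial} if its entries are given by elements of $\K[n_1,\dots,n_r]$. Let $\fh(g)$ be the smallest subalgebra whose exponential contains $g(n)^{-1}g(n')$ for all $n,n'\in R^r$.

\begin{proposition}\label{prop:polynomial}
Let $\bG$ act on $X$, and let $\cW$ be primitive of type $\fh$ over a $\bG$-invariant $\sigma$-algebra $\cY$. Let $g_1,\dots,g_\ell\colon R^r\to\bG$ be polynomial maps with $\fh(g_j)\not\subseteq\fh$ for all $j$. Let $\M$ be an invariant mean on the additive group $R^r$. If $w$ is a monomial whose support contains $\fh$, then
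\[
\M_n\int w\cdot\prod_{j=1}^\ell f_j\circ g_j(n)\,d\mu=0\qquad\text{for all }f_1,\dots,f_\ell\in L^\infty(X).
\]
\end{proposition}

\begin{proof}
We construct an action of a larger group in which $f_j\circ g_j(n)$ becomes a function invariant under a line.

\emph{Step 1: the larger system.} Choose $q\neq0$ such that $\cW\subseteq\cC_H(\cY)$ for $H=\bG(q)\cap\exp\fh$. Let $\delta$ bound the degrees of the entries of the $g_j$. The matrices $p\in\UT_d(\K[n_1,\dots,n_r])$ with $\deg p_{ik}\leq\delta(k-i)$ for $i<k$ form a unipotent group, on which $\K^r$ acts by translating the variable. Let $\wt U$ be the semidirect product, which is again unipotent. We view its elements as the maps
\[
(p,a)\colon(u,n)\mapsto(p(n)u,n+a)
\]
of $\UT_d(\K)\times\K^r$. It contains the group $\Sigma=\{(1,a):a\in\K^r\}$, the constant matrices and the maps $g_j$. Set
\[
\wt\Gamma=\{(p,a)\in\wt U:a\in R^r,\ p(R^r)\subseteq\bG(q)\}.
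\]
This subgroup is open, since it contains $(p,a)$ whenever the coordinates of $a$ and the coefficients of $p-1$ lie in $qR$. It acts on $\wt X=X\times R^r$ by the same formula, and it preserves the measure because $\M$ is invariant.

Let $\wt\cY$ be generated by the bounded families in $L^\infty(\cY)$. It is $\wt\Gamma$-invariant, and it is independent of $\cX$ over $\cY$. Put $\wt\cW=\cW\vee\wt\cY$, and define $\wt\fh$ and $\wt H$ by
\[
\exp\wt\fh=\{(p,a)\in\wt U:p(\K^r)\subseteq\exp\fh\},\qquad \wt H=\wt\Gamma\cap\exp\wt\fh .
\]

\emph{Step 2: $\wt\cW$ is primitive of type $\wt\fh$ over $\wt\cY$.} Let $v\in L^\infty(\cW)$ and $\varepsilon>0$, and choose $\phi_i\in L^\infty(\cW)$ as in \eqref{eq:compact} for $v$ and $H$. If $(p,a)\in\wt H$, then $v\circ(p,a)$ is the family $(v\circ p(n))_n$, and $p(n)\in H$ for all $n\in R^r$. So it is within $\varepsilon$ of $\sum_ic_i\phi_i$, for some $c_i\in L^\infty(\wt\cY)$ with $|c_i|\leq1$. This proves (P1). It also shows that $\wt\cW$ is $\wt H$-invariant.

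Suppose that $\gamma=(p,a)\in\wt U$ normalizes $\wt\fh$. Since $\Sigma\subseteq\exp\wt\fh$, we have $p^{-1}\Sigma p\subseteq\exp\wt\fh$. That is, $p(n+b)^{-1}p(n)\in\exp\fh$ for all $n,b\in\K^r$. Hence
\begin{equation}\label{eq:normalizer}
\gamma\in c\exp\wt\fh,\qquad\text{where }c=p(0).
\end{equation}
The constant $c$ normalizes $\exp\wt\fh$, and therefore also its subgroup of constants $\exp\fh$. If $\gamma\in\wt\Gamma$, then $c\in\bG(q)$ and $\gamma\in c\wt H$. As $c\cW=\cW$, we obtain (P2).

Let $L=\exp(R\eta)\subseteq N_{\wt\Gamma}(\wt\fh)$ with $\eta\notin\wt\fh$. Apply \eqref{eq:normalizer} to $\exp\eta$ and write $c=\exp\xi$. Then $\xi$ normalizes $\fh$, $\xi\notin\fh$ and $\xi\in\wt\fh+\K\eta$. By Lemma \ref{lem:lines}, $\wt HL$ contains a line $L'\subseteq\exp(\K\xi)$, which consists of constants. Now $\cW$ is weakly mixing for $L'$ over $\cY$. So parts (3) and (2) of Lemma \ref{lem:basic} give
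\[
\wt\cW\cap\cC_L(\wt\cY)\subseteq\wt\cW\cap\cC_{L'}(\wt\cY)=\wt\cY .
\]
This is (P3).

\emph{Step 3: conclusion.} Let $\cZ$ be the join of the $\cC_L(\wt\cY)$ over the lines $L\subseteq\wt\Gamma$ not contained in $\exp\wt\fh$. The function $F_j(x,n)=f_j(g_j(n)x)$ is invariant under $\wt\Gamma\cap g_j^{-1}\Sigma g_j$. Since $\fh(g_j)\not\subseteq\fh$, the algebraic group $g_j^{-1}\Sigma g_j$ is not contained in $\exp\wt\fh$. By Lemma \ref{lem:lines}(1), $F_j$ is therefore $\cZ$-measurable.

Write $w=w_\fh w'$, where $w'$ is the product of the other factors of $w$. By \eqref{eq:other}, $w'$ is also $\cZ$-measurable. Proposition \ref{prop:independence}(2), applied to $\wt\cW$, gives
\[
\E(w_\fh\mid\cZ)=\E(w_\fh\mid\wt\cY)=\E(w_\fh\mid\cY)=0 .
\]
So the integral of $w_\fh w'F_1\cdots F_\ell$ over $\wt X$ vanishes, which is the assertion.
\end{proof}

\section{Characteristic factors}

\subsection{Dual functions}\label{sec:dual}
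In this subsection $\bG$ acts on $X$. We fix a nonzero strictly upper triangular matrix $\tau$ over $\K$, and put $\bT=\bG\cap\exp(\K\tau)$.

Consider an extension $(X',\mu')$ of $X$, functions $f_1,\dots,f_\ell\in L^\infty(X')$, an invariant mean $\M$ on some $R^r$, and polynomial maps $g_j\colon R^r\to\bG$ with $\tau\in\fh(g_j)$ for all $j$. There is a unique $D\in L^\infty(X)$ such that
\begin{equation}\label{eq:dual}
\int\phi D\,d\mu=\M_n\int\phi\cdot\prod_{j=1}^\ell f_j\circ g_j(n)\,d\mu'\qquad(\phi\in L^\infty(X)).
\end{equation}
We call any function obtained in this way a \emph{dual function}. Let $\cA$ be the $\sigma$-algebra generated by the dual functions.

\begin{lemma}\label{lem:dual}
The dual functions span a dense subspace of $L^2(\cA)$, and $\cA$ is $\bT$-invariant. If $\cY$ is $\bG$-invariant, then $\E(\cdot\mid\cY)$ maps $L^2(\cA)$ into $L^2(\cA\cap\cY)$.
\end{lemma}

\begin{proof}
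Constants are dual functions. Let $D'$ and $D''$ be dual functions defined by extensions $X'$, $X''$ and means on $R^{r'}$, $R^{r''}$. Then $D'D''$ is the dual function defined by the extension $X'\times_\cX X''$, the iterated mean on $R^{r'+r''}$ and the two families of maps and functions together. This proves the first assertion.

Let $D$ be as in \eqref{eq:dual} and let $t\in\bT$. Then $D\circ t$ is defined by the maps $g_j(n)t$, and $\fh(g_jt)=\Ad_{t^{-1}}\fh(g_j)$ contains $\tau$. So $D\circ t$ is a dual function.

Finally, regard $X\times_\cY X'$ as an extension of $X$ through the first coordinate. The dual function defined by the functions $1\otimes f_j$, with the same maps and mean, is $\E(D\mid\cY)$.
\end{proof}

The next proposition expresses that $\cA$ is built by relatively compact extensions along lines in $\bT$.

\begin{proposition}\label{prop:orthogonal}
Let $\cU\subseteq L^\infty(X)$ be a set of functions with integral zero. Suppose that, for every $\Phi\in\cU$ and every line $L\subseteq\bT$, there are $\gamma_1,\gamma_2,\ldots\in L$ such that $\gamma_i\Phi\cdot\gamma_j\Phi\in\cU$ whenever $i\neq j$. Then $\cU$ is orthogonal to $L^2(\cA)$.
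\end{proposition}

\begin{proof}
Consider the $\bG$-invariant $\sigma$-algebras $\cY$ such that $\cU\perp L^2(\cA\cap\cY)$. The trivial $\sigma$-algebra is one of them. The join of a chain $(\cY_\alpha)$ of them is another. Indeed, every $a\in L^2(\cA\cap\bigvee_\alpha\cY_\alpha)$ is the limit of the functions $\E(a\mid\cY_\alpha)$, which lie in $L^2(\cA\cap\cY_\alpha)$ by Lemma \ref{lem:dual}. So there is a maximal such $\cY$, and we must show that $\cY=\cX$.

Suppose not, and take $\fh$, $q$ and $\cW$ from Lemma \ref{lem:existence}. Then $\wh\cW$ is $\bG$-invariant and strictly larger than $\cY$. Fix a line $L\subseteq\bT\cap\bG(q)$. Since $\bG(q)$ is normal, $\cW_\fk\subseteq\cC_L(\cY)$ for every $\fk\in\cO$ that contains $\tau$.

Let $D$ be as in \eqref{eq:dual}. If $\fk\in\cO$ does not contain $\tau$, then it contains no $\fh(g_j)$. By Proposition \ref{prop:polynomial}, applied to $\cW_\fk$ in $X'$, the function $D$ is orthogonal to every monomial whose support contains $\fk$. Hence $\E(D\mid\wh\cW)$ is measurable with respect to the join of the $\cW_\fk$ with $\tau\in\fk$. As the dual functions span a dense subspace of $L^2(\cA)$, we obtain
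\[
\cA\cap\wh\cW\subseteq\cC_L(\cY).
\]

We claim that $\cY$ can be replaced here by the $L$-invariant $\sigma$-algebra $\cA\cap\cY$. Let $a\in L^\infty(\cA\cap\wh\cW)$ and put $b=a-\E(a\mid\cC_L(\cA\cap\cY))$. Then $b$ is $\cC_L(\cY)$-measurable, and it is $\cA$-measurable by Lemma \ref{lem:basic}(1). By Lemma \ref{lem:dual},
\[
\E(b\cdot\gamma b\mid\cY)=\E(b\cdot\gamma b\mid\cA\cap\cY)\qquad(\gamma\in L).
\]
Using Lemma \ref{lem:dichotomy}(1) over $\cA\cap\cY$ and then over $\cY$, we get $\E(b\mid\cC_L(\cY))=0$. So $b=0$, and $\cA\cap\wh\cW\subseteq\cC_L(\cA\cap\cY)$.

Now let $\Phi\in\cU$ and take $\gamma_i\in L$ as in the hypothesis. By the choice of $\cY$, we have $\E(\gamma_i\Phi\cdot\gamma_j\Phi\mid\cA\cap\cY)=0$ for $i\neq j$. Lemma \ref{lem:dichotomy}(2) gives $\E(\Phi\mid\cC_L(\cA\cap\cY))=0$. Thus $\cU\perp L^2(\cA\cap\wh\cW)$, contradicting the maximality of $\cY$.
\end{proof}

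\subsection{Limits of polynomial averages}
We can now prove the first theorem of the introduction.

\begin{theorem}\label{thm:main}
Let $(X,\cX,\mu,G)$ be a measure preserving system with $G$ nilpotent, and let $g_1,\dots,g_\ell\colon\Z^r\to G$ be polynomial maps. Suppose that each $H(g_j)$ contains a nonzero power of $T\in G$. Then $\Av_n\prod_jf_j\circ g_j(n)$ is $\cZ_\infty(T)$-measurable for all $f_1,\dots,f_\ell\in L^\infty(\mu)$.
\end{theorem}

\begin{proof}
Let $f\in L^\infty(\mu)$ satisfy $\E(f\mid\cZ_\infty(T))=0$, and put
\[
c(n)=\int f\cdot\prod_jf_j\circ g_j(n)\,d\mu .
\]
By Theorem \ref{thm:walsh}, it is enough to find one invariant mean on $\Z^r$ that vanishes on $c$.

\emph{Step 1: reduction to $G=\UT_d(\Z)$.} We may assume that $G$ is finitely generated. Write it as a quotient of a finitely generated free nilpotent group, and let $k_1,\dots,k_s$ generate the kernel. Lift $T$, lift each $g_j$ to a polynomial map $g_j'$, and consider the map
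\[
(n,m)\mapsto g_j'(n)k_1^{m_1}\cdots k_s^{m_s}
\]
on $\Z^{r+s}$. Its group of increments contains the kernel, so it is the full preimage of $H(g_j)$. Neither the hypothesis nor the limit has changed. We may thus assume that $G$ is torsion free, and hence a subgroup of some $\UT_d(\Z)$.

The co-induced system consists of the maps $\omega\colon\UT_d(\Z)\to X$ with $\omega(\gamma u)=\gamma\omega(u)$ for $\gamma\in G$. It carries the product measure indexed by the cosets of $G$, and $\UT_d(\Z)$ acts on it by right translation. Evaluation at the identity is a factor map of $G$-systems onto $X$. So we may assume that $G=\UT_d(\Z)$. If $T=1$ then $f=0$, so we assume that $\tau=\log T\neq0$.

\emph{Step 2: an action of $\bG$.} Let $\Omega=\bigoplus_\N\Z$ and fix an invariant mean $\M_h$ on it. Elements of $R$ are integer valued functions on $\Omega$. Thus $\bG$ acts on $X\times\Omega$ by
\[
\gamma(x,h)=(\gamma(h)x,h).
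\]
For $a\in R$, the matrix $T^a=\exp(a\tau)=\sum_k\binom ak(T-1)^k$ belongs to $\bT$. The entries of $g_j$ are integer polynomials, so they define a polynomial map $g_j\colon R^r\to\bG$. We have $H(g_j)\subseteq\exp\fh(g_j)$, and therefore $\tau\in\fh(g_j)$.

\emph{Step 3: the set $\cU$.} Let $\cU$ consist of the functions
\[
\Phi_S(x,h)=\prod_{a\in S}f(T^{a(h)}x),
\]
where $S\subseteq R$ is finite and nonempty, and the difference of any two distinct elements of $S$ is nonconstant. These functions have integral zero. For $|S|=1$ this holds because $\int f\,d\mu=0$. For $|S|\geq2$, subtract one element of $S$ from all the exponents and apply Theorem \ref{thm:single} in the finitely many variables that occur.

Every line in $\bT$ contains $\{T^a:a\in qR\}$ for some $q\neq0$. Given $S$, put $\gamma_i=T^{-qh_i}$ for each of the infinitely many variables $h_i$ that occur neither in $q$ nor in $S$. For $i\neq j$ and $a,a'\in S$, the polynomial $a-a'+q(h_i-h_j)$ is nonconstant. Hence
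\[
\gamma_i\Phi_S\cdot\gamma_j\Phi_S=\Phi_{(S+qh_i)\cup(S+qh_j)}\in\cU .
\]

By Proposition \ref{prop:orthogonal}, $f=\Phi_{\{0\}}$ is orthogonal to every dual function on $X\times\Omega$. For an invariant mean $\M_n$ on $R^r$, this gives
\[
\M_n\M_h\,c(n(h))=0 .
\]
Since $\Z^r\subseteq R^r$, the functional $b\mapsto\M_n\M_hb(n(h))$ is an invariant mean on $\Z^r$. This completes the proof.
\end{proof}

\begin{corollary}\label{cor:characteristic}
Let $G$ be a nilpotent group acting on $(X,\cX,\mu)$, let $g_0,\dots,g_\ell\colon\Z^r\to G$ be polynomial maps and let $f_0,\dots,f_\ell\in L^\infty(\mu)$. Fix $i$, and suppose that $H(g_jg_i^{-1})$ contains a nonzero power of $T\in G$ for every $j\neq i$. If $\E(f_i\mid\cZ_\infty(T))=0$, then
\[
\Av_n\Big|\int\prod_{j=0}^\ell f_j\circ g_j(n)\,d\mu\Big|=0 .
\]
\end{corollary}

\begin{proof}
By induction on $s$, we have $\nnorm{f_i\otimes f_i}_s\leq\nnorm{f_i}_{s+1}^2=0$, where the first seminorm is taken for $T\times T$. Compose the integrand with $g_i(n)^{-1}$ and apply Theorem \ref{thm:main} to the functions $f_j\otimes f_j$ on $X\times X$. This shows that the square of the integral has average zero.
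\end{proof}

This covers arithmetic progressions in nilpotent groups. Let $a_1,\dots,a_r$ generate $G$, put $t(n)=a_1^{n_1}\cdots a_r^{n_r}$ and take $g_j=t^j$. Then $H(g_jg_i^{-1})$ contains every $a_k^{j-i}$, so it has finite index. The hypothesis on the increments thus holds for every $T\in G$.

\begin{theorem}\label{thm:pairwise}
Let $T_1,\dots,T_\ell$ generate a nilpotent group of measure preserving transformations, let $p_1,\dots,p_\ell$ be pairwise independent integer polynomials on $\Z^r$, and let $f_1,\dots,f_\ell\in L^\infty(\mu)$. If $\E(f_i\mid\cZ_\infty(T_i))=0$ for some $i$, then $\Av_n\prod_jf_j\circ T_j^{p_j(n)}=0$ in $L^2(\mu)$.
\end{theorem}

\begin{proof}
Put $g_0=1$ and $g_j(n)=T_j^{p_j(n)}$. As $p_i$ is nonconstant, $H(g_0g_i^{-1})$ contains a nonzero power of $T_i$. Let $j\neq0,i$. By independence, the vectors
\[
(p_i(n)-p_i(0),\,p_j(n)-p_j(0)),\qquad n\in\Z^r,
\]
generate a subgroup of finite index in $\Z^2$. So the image of $H(g_jg_i^{-1})$ in the abelianization of $\langle T_i,T_j\rangle$ has finite index. It follows that $H(g_jg_i^{-1})$ has finite index in $\langle T_i,T_j\rangle$, and contains a nonzero power of $T_i$. By Corollary \ref{cor:characteristic}, the limit is orthogonal to every $f_0\in L^\infty(\mu)$.
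\end{proof}

\section{Joint ergodicity}

Throughout this section, $T_1,\dots,T_\ell$ generate a nilpotent group $G$ of measure preserving transformations of $(X,\cX,\mu)$. After removing a null set, we assume that $G$ acts at every point. We write $e(t)=e^{2\pi it}$. A real polynomial is called \emph{rational} if its coefficients, except possibly the constant term, are rational.

\subsection{Nilsequences along polynomials}
In this subsection we show that only polynomial phases can obstruct equidistribution. The reduction to affine maps follows the idea of \cite{FKr}.

For a nilsequence $\psi$, let $A(\psi)$ be the smallest closed, shift invariant, unital $*$-subalgebra of $\ell^\infty(\Z,\mathbb C)$ that contains it. Let
\[
P(\psi)=\{Q\in\R[m]:e(Q)\in A(\psi)\},\qquad
\psi^\flat(m)=\lim_{q\to\infty}\Av_k\psi(m+q!\,k).
\]
Note that $P(\psi)$ is an additive group. If $\psi(m)=F(a^mz)$ in a minimal nilsystem, then $\psi^\flat(m)$ is the mean of $F$ on the connected component of $a^mz$. By uniform approximation, $\psi^\flat$ is defined for every nilsequence.

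\begin{lemma}\label{lem:nilsequences}
Let $\psi_1,\dots,\psi_\ell$ be nilsequences and let $p_1,\dots,p_\ell$ be integer polynomials on $\Z^r$. Suppose that, for $Q_i\in P(\psi_i)$, the polynomial $\sum_iQ_i\circ p_i$ is rational only if every $Q_i$ is rational. Then
\[
\Av_n\prod_i\psi_i(p_i(n))=\Av_n\prod_i\psi_i^\flat(p_i(n)).
\]
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:nil}(2) to approximate each $\psi_i$ uniformly inside $A(\psi_i)$. It is then enough to prove the identity for sequences $F_i(a_i^mz_i)$, where the $i$-th nilsystem is minimal and $(F(a_i^mz_i))_m\in A(\psi_i)$ for every continuous $F$.

Let $q_i$ be the number of components of the $i$-th nilmanifold. Choose $q\in\N$ such that $p_i(qn+b)\equiv p_i(b)\pmod{q_i}$ for all $i$ and all $n,b\in\Z^r$. Fix $b$, and let $Y_i$ be the component of $a_i^{p_i(b)}z_i$. The map $a_i^{q_i}$ is minimal on $Y_i$. It suffices to show that $(a_i^{p_i(qn+b)}z_i)_i$ is equidistributed in $\prod_iY_i$.

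By Theorem \ref{thm:nil}(3), we need only test products $\chi_1\otimes\dots\otimes\chi_\ell$ of characters of the factor tori of the $Y_i$, not all trivial. Since $a_i^{q_i}$ acts on its torus by a unipotent affine map, there is $Q_i\in\R[m]$ with
\[
\chi_i(a_i^mz_i)=e(Q_i(m))\qquad\text{for }m\equiv p_i(b)\pmod{q_i}.
\]
If $\chi_i$ is nontrivial, it takes infinitely many values on this dense orbit, so $Q_i$ is not rational.

Let $\theta(m)$ equal $e(Q_i(m))$ on this residue class and $0$ elsewhere. Then $\theta\in A(\psi_i)$. By Lagrange interpolation, there is $C\in\N$ such that, for each $0\leq c<q_i$, the polynomial $CQ_i(m)$ is an integer combination of the polynomials $Q_i(m+c+q_ik)$, $k\in\Z$. So $e(CQ_i)$ is a sum, over the residue classes, of products of shifts of $\theta$ and $\overline\theta$. Thus $CQ_i\in P(\psi_i)$, and we may take the same $C$ for all $i$.

By hypothesis, $\sum_iQ_i(p_i(qn+b))$ is not rational. By Weyl's theorem, its exponential has average zero, as required.
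\end{proof}

\subsection{Absence of resonances}
We now show that the hypothesis of Lemma \ref{lem:nilsequences} holds along almost every orbit. We use the following theorem of P.~Hall \cite{Ha}: if $\Gamma$ is a finitely generated nilpotent group, then every simple $\Z[\Gamma]$-module is finite.

\begin{lemma}\label{lem:hall}
Let $d\geq1$, and let $w_{i,k}\colon X\to\R/\Q$, for $1\leq i\leq\ell$ and $1\leq k\leq d$, satisfy
\begin{equation}\label{eq:shift}
w_{i,k}(T_i^mx)=\sum_{s=k}^d\binom skm^{s-k}w_{i,s}(x)\qquad(x\in X,\ m\in\Z).
\end{equation}
Let $c_{ijk}\in\Q$, and let $E$ be a set of positive measure on which
\begin{equation}\label{eq:relation}
w_{i,1}=\sum_{j=1}^\ell\sum_{k=2}^dc_{ijk}w_{j,k}\qquad(1\leq i\leq\ell).
\end{equation}
Then there is a point of $E$ at which all the $w_{i,k}$ vanish.
\end{lemma}

\begin{proof}
Let $F$ be the free nilpotent group on $t_1,\dots,t_\ell$ of the same step as $G$. Let $C\in\N$ be divisible by $d!$ and by the denominators of the $c_{ijk}$, and put $B=\Z[1/C][y,y^{-1}]$. Let $V$ be the quotient of the free $B[F]$-module with basis $(v_{i,k})$ by the submodule generated by the elements
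\begin{equation}\label{eq:relators}
t_iv_{i,k}-\sum_{s=k}^d\binom skv_{i,s}
\qquad\text{and}\qquad
v_{i,1}-\sum_{j=1}^\ell\sum_{k=2}^dc_{ijk}y^{k-1}v_{j,k}.
\end{equation}

We claim that $V=0$. Otherwise $V$, being finitely generated, has a simple quotient $V'$. The ring $B[F]$ is a quotient of $\Z[F\times\Z^2]$, so $V'$ is finite by Hall's theorem. It is a vector space over $\mathbb F_p$ for a prime $p$ not dividing $C$, and hence $p>d$.

The image of $F\times\Z^2$ in $\mathrm{GL}(V')$ is a finite nilpotent group. Its Sylow $p$-subgroup is normal and fixes a nonzero vector, so it is trivial by simplicity. Hence $t_i$ acts on $V'$ with order prime to $p$. On the $\mathbb F_p$-span of $v_{i,1},\dots,v_{i,d}$ it acts unipotently, and therefore trivially. Since $p>d$, the first relations in \eqref{eq:relators} give successively $v_{i,d}=\dots=v_{i,2}=0$ in $V'$. The second relations then give $v_{i,1}=0$. So $V'=0$, a contradiction.

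Thus, in the free module, each $v_{i,k}$ is a $B$-linear combination of elements $\gamma\rho$. Here $\rho$ is one of the elements \eqref{eq:relators}, and $\gamma$ belongs to a fixed finite set $S\subseteq F$, which we take to contain $1$. For $n\in\Z$, let $\delta_n\colon F\to G$ be the homomorphism with $\delta_n(t_i)=T_i^{-n}$. By Theorem \ref{thm:recurrence}, there are $n\geq1$ and
\[
x\in\bigcap_{\gamma\in S}\delta_n(\gamma)E\subseteq E .
\]

Make the set of all functions $X\to\R/\Q$ a $B[F]$-module by $\gamma w=w\circ\delta_n(\gamma)^{-1}$ and $yw=w/n$. Map the free module to it by $v_{i,k}\mapsto n^kw_{i,k}$. By \eqref{eq:shift} and \eqref{eq:relation}, the image of each $\rho$ vanishes on $E$. So the image of $\gamma\rho$ vanishes at $x$ for every $\gamma\in S$. We conclude that $n^kw_{i,k}(x)=0$, and hence $w_{i,k}(x)=0$, for all $i$ and $k$.
\end{proof}

\begin{proposition}\label{prop:resonance}
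Let $p_1,\dots,p_\ell$ be independent integer polynomials. Let $f_i\in L^\infty(\mu)$ be such that $\psi_{i,x}(m)=f_i(T_i^mx)$ is a nilsequence for almost every $x$. Then $\psi_{1,x},\dots,\psi_{\ell,x}$ satisfy the hypothesis of Lemma \ref{lem:nilsequences} for almost every $x$.
\end{proposition}

\begin{proof}
We first select the polynomial phases measurably. For $d\geq1$, let $\Delta_d\subseteq\mathbb C^\Z$ be the set of sequences $z$ such that
\[
\sup_m|z(m)-e(Q(m))|\leq2^{-d-1}
\]
for some real polynomial $Q$ of degree at most $d$.

The map $Q-Q(0)\colon\Z\to\R/\Z$ is determined by $z$. Indeed, the difference of two choices of $Q$ is congruent modulo $1$ to a real sequence bounded by $2^{-d-2}$. The differences of order $d+1$ of this sequence are integers of absolute value at most $1/2$, so they vanish. The sequence is then a bounded polynomial, hence constant. The polynomial maps $\Z\to\R/\Z$ of degree at most $d$ form a compact group. It follows that $\Delta_d$ is closed in the product topology, and that $Q-Q(0)$ depends continuously on $z\in\Delta_d$.

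Let $\mathcal F_i$ be the countable algebra generated over $\Q(\sqrt{-1})$ by $1$ and the functions $f_i\circ T_i^m$. Fix $d$ and $\phi_i\in\mathcal F_i$ for $1\leq i\leq\ell$. The set $X_i=\{x:(\phi_i(T_i^mx))_m\in\Delta_d\}$ is measurable and $T_i$-invariant. For $x\in X_i$, let $Q_{i,x}$ be a corresponding polynomial. Define
\[
E=\Big\{x\in\bigcap_iX_i:\ \sum_iQ_{i,x}\circ p_i\text{ is rational, and some }Q_{i,x}\text{ is not}\Big\}.
\]
This set is measurable and does not depend on the choice of the $Q_{i,x}$. If $Q\in P(\psi_{i,x})$, then $e(Q)$ is a uniform limit of sequences $(\phi(T_i^mx))_m$ with $\phi\in\mathcal F_i$. So every point at which the hypothesis of Lemma \ref{lem:nilsequences} fails belongs to one of the countably many sets $E$. It remains to prove that $\mu(E)=0$.

For $x\in X_i$ and $1\leq k\leq d$, let $w_{i,k}(x)\in\R/\Q$ be the class of the coefficient of $m^k$ in $Q_{i,x}$. Put $w_{i,k}=0$ outside $X_i$. These functions are well defined. They satisfy \eqref{eq:shift}, because $Q_{i,x}(\cdot+m)$ is a valid choice of polynomial at $T_i^mx$.

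By independence, there are linear functionals $\lambda_i$ on $\Q[n_1,\dots,n_r]$ with $\lambda_i(1)=0$, $\lambda_i(p_i)=1$ and $\lambda_i(p_j)=0$ for $j\neq i$. Extend them $\R$-linearly. Applying $\lambda_i$ to $\sum_jQ_{j,x}\circ p_j$ shows that \eqref{eq:relation} holds on $E$, with $c_{ijk}=-\lambda_i(p_j^k)$. At each point of $E$, some $w_{i,k}$ is nonzero. By Lemma \ref{lem:hall}, $\mu(E)=0$.
\end{proof}

\subsection{The rational Kronecker factors}
Now we prove the main result of this section.

\begin{theorem}\label{thm:rational}
Let $T_1,\dots,T_\ell$ generate a nilpotent group of measure preserving transformations, and let $p_1,\dots,p_\ell$ be independent integer polynomials on $\Z^r$. For all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
\[
\Av_n\prod_{i=1}^\ell f_i\circ T_i^{p_i(n)}=\Av_n\prod_{i=1}^\ell\E(f_i\mid\Krat(T_i))\circ T_i^{p_i(n)}\qquad\text{in }L^2(\mu).
\]
If every $T_i$ is totally ergodic, both sides equal $\prod_i\int f_i\,d\mu$.
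\end{theorem}

\begin{proof}
By Theorem \ref{thm:pairwise}, and since $\Krat(T_i)\subseteq\cZ_\infty(T_i)$, we may assume that each $f_i$ is $\cZ_\infty(T_i)$-measurable. Both sides depend $L^1$-continuously on uniformly bounded functions $f_i$. By the martingale theorem and Theorem \ref{thm:nil}(1), we may therefore assume that $\psi_{i,x}(m)=f_i(T_i^mx)$ is a nilsequence for almost every $x$.

By Birkhoff's theorem for the transformations $T_i^{q!}$ and the martingale theorem,
\[
\psi_{i,x}^\flat(m)=\E(f_i\mid\Krat(T_i))(T_i^mx)
\]
for almost every $x$ and all $m$. Proposition \ref{prop:resonance} and Lemma \ref{lem:nilsequences} now give the identity almost everywhere. By bounded convergence, it holds in $L^2(\mu)$. Finally, $\Krat(T_i)$ is trivial when $T_i$ is totally ergodic.
\end{proof}

\subsection{Applications}
Our first application is a lower bound of Khintchine type. For commuting transformations it was proved in \cite{FKu}, and we deduce it from the limit formula in the usual way.

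\begin{corollary}\label{cor:khintchine}
Let $T_1,\dots,T_\ell$ generate a nilpotent group of measure preserving transformations, and let $p_1,\dots,p_\ell$ be linearly independent integer polynomials on $\Z^r$ vanishing at $0$. For every $A\in\cX$ and $\varepsilon>0$, the set
\[
\big\{n\in\Z^r:\mu\big(A\cap T_1^{-p_1(n)}A\cap\dots\cap T_\ell^{-p_\ell(n)}A\big)>\mu(A)^{\ell+1}-\varepsilon\big\}
\]
is syndetic.
\end{corollary}

\begin{proof}
Put $u_i=\E(1_A\mid\Krat(T_i))$. Since $p_i(0)=0$, there is $q\in\N$ such that $\|u_i\circ T_i^{p_i(qn)}-u_i\|_2<\varepsilon/(2\ell)$ for all $i$ and $n$. Theorem \ref{thm:rational}, applied to the polynomials $p_i(qn)$, gives
\[
\Av_n\mu\Big(A\cap\bigcap_iT_i^{-p_i(qn)}A\Big)\geq\int1_A\,u_1\cdots u_\ell\,d\mu-\frac\varepsilon2\geq\mu(A)^{\ell+1}-\frac\varepsilon2 .
\]
The last step is Chu's inequality \cite{Ch}, which states that $\int f\prod_{i=1}^\ell\E(f\mid\cY_i)\,d\mu\geq(\int f\,d\mu)^{\ell+1}$ for bounded $f\geq0$ and arbitrary $\sigma$-algebras $\cY_i$. As the bound holds along every F\o lner sequence, the set is syndetic.
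\end{proof}

The constant $\mu(A)^{\ell+1}$ is optimal, as the case of a single mixing transformation shows. We end with a topological consequence.

\begin{corollary}\label{cor:dense}
Let $T_1,\dots,T_\ell$ be homeomorphisms of a compact metric space $X$ that generate a nilpotent group and preserve a probability measure $\mu$ of full support. Suppose that one of the following holds:
\begin{enumerate}[label=(\arabic*)]
\item each $T_i$ is totally ergodic for $\mu$, and $p_1,\dots,p_\ell$ are independent;
\item each $T_i$ is weakly mixing for $\mu$, and $p_1,\dots,p_\ell$ are pairwise independent.
\end{enumerate}
Then $\{(T_1^{p_1(n)}x,\dots,T_\ell^{p_\ell(n)}x):n\in\Z^r\}$ is dense in $X^\ell$ for every $x$ in a dense $G_\delta$ set of full measure.
\end{corollary}

\begin{proof}
Let $U_1,\dots,U_\ell$ be nonempty open sets. By Theorem \ref{thm:rational} in case (1), and Theorem \ref{thm:pairwise} in case (2),
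\[
\Av_n\prod_i1_{U_i}\circ T_i^{p_i(n)}=\prod_i\mu(U_i)>0 .
\]
So the open set $\bigcup_n\bigcap_iT_i^{-p_i(n)}U_i$ has full measure, and hence it is dense. We intersect these sets over all choices of the $U_i$ in a countable base.
\end{proof}

\end{document}
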